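# Symmetric formal Fourier–Jacobi series are modular over every ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that symmetric formal Fourier–Jacobi series of any genus $g\ge2$ are Siegel modular forms with arbitrary coefficients, in particular in every positive characteristic. Finitely many Fourier–Jacobi coefficients suffice, and their number does not depend on the coefficient module. At level $N\ge3$ we prove the same for every vector bundle over every $\mathbb Z[1/N,\zeta_N]$-algebra. The proof takes place in characteristic $p$ and yields the complex case as a consequence.

## 1. Introduction

### Previous results

Aoki [Ao] proved that scalar symmetric formal Fourier–Jacobi series of genus 2 over $\mathbb C$ are Siegel modular forms. Bruinier [Br] and Raum [Ra1] proved the vector valued version. Bruinier and Raum [BR1] extended it to every genus $g\geq 2$. In [BR2] they interpreted such series as formal sections along the boundary and gave a Grothendieck–Lefschetz proof, assuming a bound on the affine covering number that is known for $g\le4$.

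Pollack [Po] gave another proof for cusp forms and treated other tube domains. Paramodular groups are treated in [AIP], and unitary groups in [Xi, Ra2]. Kramer [Kr2] extended the theorem of [BR1] to series over $\mathbb Z$. Flores [Fl, Question 1] asked whether a stronger vanishing statement for $H^1$ holds.

All these results concern coefficients of characteristic zero. They do not settle the problem modulo $p$, because a symmetric series modulo $p$ need not lift. For example, the Hasse invariant has no lift of level one and weight $p-1$ when $p=2,3$.

### New results

Throughout, $g\ge2$, $d=g(g+1)/2$ and $T[u]=u^tTu$. Let $\mathcal A_g$ be the stack over $\mathbb Z$ of principally polarized abelian schemes, and let $\omega$ be its Hodge line bundle. For an abelian group $M$ put
$$\mathrm M_k(M)=H^0(\mathcal A_g,\omega^k\otimes M).$$

Let $\mathcal U\to\mathcal A_{g-1}$ be the universal abelian scheme. Let $\mathcal L$ be the pullback of the Poincaré bundle along the graph of the polarization. A section $\phi\in H^0(\mathcal U,\omega^k\otimes\mathcal L^j\otimes M)$ is determined by its Fourier expansion $\sum c(n,r)q^n\zeta^r$ on Mumford's degenerating family (see [Kr1]). We write
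$$a(T)=c(n,r),\qquad T=\begin{pmatrix}n&r/2\\ r^t/2&j\end{pmatrix}.$$
We call $\phi$ a *Jacobi form* of weight $k$ and index $j$ if $a(T)=0$ unless $T\ge0$. For $M=\mathbb C$ this is the classical notion.

For $1\le m\le\infty$, let $\mathrm{FM}_k^{<m}(M)$ be the group of families $(\phi_j)_{0\le j<m}$ of Jacobi forms of weight $k$ and index $j$ such that
$$a(T[u])=\det(u)^k\,a(T)\qquad(u\in \mathrm{GL}_g(\mathbb Z))\tag{1}$$
whenever $T$ and $T[u]$ both have lower right entry in $[0,m)$. For $m=\infty$ these are the symmetric formal Fourier–Jacobi series.

**Theorem 1.** *For every $g\ge2$ and $k\in\mathbb Z$ there is an integer $m_0$ with the following property. For every abelian group $M$ and every $m_0\le m\le\infty$, the Fourier–Jacobi expansion*
$$\mathrm M_k(M)\longrightarrow \mathrm{FM}_k^{<m}(M)$$
*is bijective.*

For the vector valued version, let $N\ge3$ and $\Lambda=\mathbb Z[1/N,\zeta_N]$. Let $X/\Lambda$ be the moduli scheme with full symplectic level $N$ structure, and let $\bar X$ be its perfect cone compactification. Let $B$ be the Cartier multiple of the boundary fixed in §2, where we also define symmetric series with values in a vector bundle.

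**Theorem 2.** *Let $R$ be any $\Lambda$-algebra and $\mathcal E$ any vector bundle on $\bar X_R$. There is an integer $m_0$ such that the following hold for all $m\ge m_0$ and all $R$-modules $M$.*

*(a) $H^i(\bar X_R,\mathcal E(-mB)\otimes_RM)=0$ for $i=0,1$.*

*(b) Every symmetric Fourier–Jacobi series of length $m$, or of infinite length, with values in $\mathcal E\otimes_RM$ is the expansion of a unique element of $H^0(\bar X_R,\mathcal E\otimes_RM)$.*

For $R=\mathbb C$ and suitable $N$, the half-integral weights and representations in [Br] define particular bundles $\mathcal E$.

Write $\operatorname{cd}$ for the coherent cohomological dimension.

**Corollary 3.** *(a) For every field $\kappa$ over $\Lambda$ we have $\operatorname{cd}(X_\kappa)\le d-2$.*

*(b) Let $\bar{\mathcal A}_g/\mathbb Z$ be the toroidal compactification for a projective cone decomposition, with boundary ideal $\mathcal J$. Then $\varprojlim_mH^1(\bar{\mathcal A}_g,\omega^k\otimes\mathcal J^m)=0$ for all $k$.*

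Part (b) is the vanishing asked for by Flores.

For $m=\infty$ and $M=\mathbb C$ or $\mathbb Z$, Theorem 1 is the result of [BR1] or [Kr2]. To my knowledge, the following are new: positive characteristic and torsion coefficients, the uniformity of $m_0$ in $M$, and the vanishing theorem. The proof does not give an explicit value of $m_0$.

### Method

In characteristic $p$ and for $g\geq 3$, we extend a formal section from the boundary to formal neighbourhoods of the loci of abelian varieties containing an elliptic curve. A dimension count shows that these extensions agree where the loci meet. The loci cover the closure of the one-dimensional Ekedahl–Oort stratum, and a formal section along that complete curve extends to all of $X$. A vanishing bound that is uniform in $p$ then gives arbitrary coefficients.

The use of formal sections follows [BR2, Kr2]. Their relation to cohomological dimension is due to Grothendieck and Hartshorne [Ha].

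## 2. The compactification and symmetric series

We use the following standard facts. See [FC, Chapters IV and V] for the general theory, [La] for non-smooth projective cone decompositions, and [SB] for the perfect cone decomposition. The cones of that decomposition are spanned by the matrices $vv^t$, where $v$ runs over the minimal vectors of a positive definite form. We refer to these primitive vectors $v\in\mathbb Z^g/\pm1$ as the *rays* of the cone.

**(C1)** The scheme $\bar X$ is projective over $\Lambda$. As a stratified scheme it is étale locally a toric scheme over $\Lambda$. Its geometric fibres are irreducible, normal and Cohen–Macaulay. In each of them, the closure of any component of a stratum contains a zero-dimensional stratum.

The action of $\mathrm{GSp}_{2g}(\mathbb Z/N)$ on the torsor $X\to\mathcal A_g[1/N]$ extends to $\bar X$. The subgroup $G=\mathrm{Sp}_{2g}(\mathbb Z/N)$ permutes the boundary divisors of each geometric fibre transitively. On geometric fibres, the maps that lower the level are quotients by finite groups.

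**(C2)** Let $D=\bar X\setminus X$, with its reduced structure. There are integers $b,c>0$ such that $B=cD$ is a relative Cartier divisor and $L=\omega^b(-B)$ is ample.

**(C3)** A stratum $x$ of relative dimension zero corresponds to a maximal cone $\sigma$, and every maximal cone occurs. The completion along $x$ gives a flat map
$$S_x=\operatorname{Spec}\Lambda[[q^T: NT\text{ half-integral},\ T[v]\ge0\text{ for all rays $v$ of }\sigma]]\longrightarrow\bar X,$$
and $\omega$ is trivialized on $S_x$. The branches of $D$ correspond to the rays $v$ of $\sigma$. The monomial $q^T$ has order $N\,T[v]$ along the branch $v$.

**(C4)** Let $X'$ be the union of $X$ and the strata of codimension one. Let $\mathcal A_g'$ be its analogue of level one. Then $X'\to\mathcal A'_g\otimes\Lambda$ is a $G$-cover, tamely ramified with index $N$ along the boundary.

The completion of $\mathcal A_g'$ along its boundary is the quotient of $\operatorname{Spf}_{\mathcal U}\prod_{j\ge0}\mathcal L^j$ by $\pm1$. Thus the sections of $\omega^k\otimes M$ on the $m$-fold boundary divisor are the families
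$$(\phi_j)_{0\le j<m},\qquad \phi_j\in H^0(\mathcal U,\omega^k\otimes\mathcal L^j\otimes M),\qquad (-1)^{gk}\phi_j=\phi_j.$$
On the branch $v=ue_g$ of $S_x$, where $u\in\mathrm{GL}_g(\mathbb Z)$, such a family has the expansion
$$\sum_{T[v]<m}\det(u)^k\,a(T[u])\,q^T.\tag{2}$$

We will also use (C1)–(C3) in genus one, where they are classical.

**Definition.** In the setting of Theorem 2, let $\mathcal F$ be the direct image of $\mathcal E\otimes_RM$ on $\bar X$. A *Fourier–Jacobi series of length $m$* is a section of the restriction of $\mathcal F$ to the scheme $mB\cap X'$. It records the first $cm$ Fourier–Jacobi coefficients at each cusp of corank one.

Its pullback to $S_x$ gives one truncated Fourier series on each branch. We call the series *symmetric* if, for every $x$, these come from a single Fourier series. Precisely, the pullback must extend to a section over $S_x\times_{\bar X}mB$. A series of infinite length is a compatible system of such series for all $m$.

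**Lemma 4.** *If $m<\infty$ is divisible by $c$, every element of $\mathrm{FM}_k^{<m}(M)$ pulls back to a symmetric series of length $Nm/c$ with values in $\omega^k\otimes_{\mathbb Z} M$.*

*Proof.* Only finitely many Jacobi forms are involved, so we may assume that $M$ is finitely generated. Relation (1) for $u=-1$ gives $(-1)^{gk}\phi_j=\phi_j$. By (C4) we obtain a section on $NmD\cap X'$.

Suppose that $T\geq 0$ and that $T[ue_g]<m$ for some $u\in\mathrm{GL}_g(\mathbb Z)$. Put $a(T)=\det(u)^ka(T[u])$. By (1) this does not depend on $u$. Now sum $a(T)q^T$ over all $T\ge0$ such that $T[v]<m$ for some ray $v$ of $\sigma$. This sum is a section on $S_x$, and it restricts to (2) on every branch. ∎

**Lemma 5.** *Restriction identifies $H^0(mB,\mathcal F|_{mB})$ with the group of symmetric series of length $m$.*

*Proof.* Put $Z=mB$, and let $j:Z^\circ=Z\cap X'\to Z$ be the inclusion. The scheme $Z$ is flat over $\Lambda$ with Cohen–Macaulay fibres.

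We claim that if a closed set $S\subset Z$ has codimension at least $r$ in every fibre, then
$$\mathcal H^i_S(\mathcal F|_Z)=0\qquad(i<r).\tag{3}$$
Locally on $\bar X$, the sheaf $\mathcal F$ is a direct summand of a finite sum of copies of $\mathcal O\otimes_\Lambda M$. By direct limits and dévissage we may assume $\mathcal F=\mathcal O\otimes\Lambda/\mathfrak p$ with $\mathfrak p$ prime. Then (3) follows from the Cohen–Macaulay property.

The case $r=1$ shows that $\mathcal F|_Z\to j_*(\mathcal F|_{Z^\circ})$ is injective. Sections on $Z$ clearly restrict to symmetric series.

Conversely, let $s$ be symmetric. Let $S\subset Z\setminus Z^\circ$ be the support of its image in the cokernel of this injection; it is a closed set. By flat base change to $S_x$, the set $S$ is disjoint from each stratum $x$ in (C3). By (C1), it therefore contains no irreducible component of any fibre of $Z\setminus Z^\circ$. So $S$ has codimension at least 2 in every fibre of $Z$. The section $s$ extends to $Z\setminus S$ by the definition of $S$, and then to $Z$ by (3). ∎

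## 3. Formal sections on varieties

In this section all schemes are separated and of finite type over an algebraically closed field.

We recall two facts from [Ha]. Cohomological dimension is unchanged under finite surjective morphisms. An irreducible non-complete variety $V$ has $\operatorname{cd}V<\dim V$ (Lichtenbaum's theorem). The next lemma is also known; see [RV].

**Lemma 6.** *Let $V=V_r\supset\dots\supset V_0\supset V_{-1}=\emptyset$ be closed subsets such that each $V_i\setminus V_{i-1}$ is affine. Then $\operatorname{cd}V\le r$.*

*Proof.* The case $r=0$ is clear. For $r>0$, let $j$ be the inclusion of $V\setminus V_{r-1}$. For quasi-coherent $\mathcal F$, the sheaf $j_*j^*\mathcal F$ has no higher cohomology. The kernel and cokernel of $\mathcal F\to j_*j^*\mathcal F$ are supported on $V_{r-1}$. Hence $\operatorname{cd}V\le\operatorname{cd}V_{r-1}+1$. ∎

Let $Y\subset P$ be a closed subscheme with ideal $I$. A *formal section* of a coherent sheaf $\mathcal F$ along $Y$ is an element of $\varprojlim_m H^0(P,\mathcal F/I^m\mathcal F)$.

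**Lemma 7.** *Let $P$ be projective and put $U=P\setminus Y$. Suppose that $\mathcal F|_U$ has a finite filtration whose graded pieces are reflexive sheaves on normal closed subvarieties $V\subset U$ with $\operatorname{cd}V\le\dim V-2$. Then every formal section of $\mathcal F$ along $Y$ comes from a unique element of $H^0(P,\mathcal F)$.*

*Proof.* Write $K^\bullet$ for dualizing complexes. Grothendieck duality and Deligne's formula [De] give
$$\varinjlim_mH^i(P,I^m\mathcal F)^*=\varinjlim_m\operatorname{Ext}_P^{-i}(I^m\mathcal F,K_P^\bullet)=\operatorname{Ext}_U^{-i}(\mathcal F|_U,K_U^\bullet).\tag{4}$$
Suppose this vanishes for $i=0,1$. Then the two inverse systems of finite-dimensional spaces $H^i(P,I^m\mathcal F)$ are pro-zero, and the lemma follows from the long exact cohomology sequence.

By dévissage it therefore suffices to show that $\operatorname{Ext}_V^{-i}(\mathcal G,K_V^\bullet)=0$ for $i=0,1$ and each graded piece $\mathcal G$. Put $n=\dim V$ and $\mathcal K^j=\mathcal Ext^{-j}(\mathcal G,K_V^\bullet)$ for $0\le j\le n$. The relevant terms of the local-to-global spectral sequence are $H^{j-i}(V,\mathcal K^j)$. For $j=n$ they vanish by hypothesis.

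Let $j<n$, and let $y$ be a point whose closure has dimension $\delta$. By local duality, $\mathcal K^j_y\ne0$ only if $H^{j-\delta}_{\mathfrak m_y}(\mathcal G_y)\ne0$. Since $\mathcal G_y$ has depth at least $\min(2,n-\delta)$, this forces $j-\delta\ge2$. So the support of $\mathcal K^j$ has dimension at most $j-2$, and these terms vanish too. ∎

A formal section $s$ along $Y$ has a *germ* $s_y$ in the completed stalk $\hat{\mathcal F}_y$ at each point $y\in Y$. It is determined by its germs.

**Lemma 8.** *Let $P$ be a normal variety, $Y\subset P$ a connected closed subset, and $\mathcal E$ a vector bundle. Two formal sections of $\mathcal E$ along $Y$ with the same germ at one point are equal.*

*Proof.* Let $s$ be their difference, and let $y\in Y$ be a specialization of $y'\in Y$. It suffices to show that $s_y=0$ if and only if $s_{y'}=0$.

Put $A=\hat{\mathcal O}_{P,y}$. This is a domain because $P$ is normal. Choose a prime $\mathfrak P$ of $A$ over $y'$, and let $A'$ be the completion of $A_{\mathfrak P}$. The map $A\to A'$ is injective. The map $\hat{\mathcal O}_{P,y'}\to A'$ is faithfully flat, hence also injective. The germs $s_y$ and $s_{y'}$ have the same image in $\mathcal E\otimes A'$, which proves the claim. ∎

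## 4. Characteristic $p$

In this section $X$, $\bar X$ and $B$ denote the fibres over an algebraically closed field $\kappa$ of characteristic $p\nmid N$. We write $A_h$ for the coarse moduli space of $\mathcal A_{h,\kappa}$.

**Theorem 9.** *Let $\mathcal E$ be a vector bundle on $\bar X$. Every formal section of $\mathcal E$ along $B$ comes from a unique global section.*

### 4.1. Abelian varieties containing an elliptic curve

Let $\dagger$ denote the adjoint with respect to principal polarizations, and let $\operatorname{Tr}$ denote the trace on the Tate module. For $e\ge1$ prime to $p$, let $V_e\to X$ parametrize the endomorphisms $u$ of the universal abelian scheme $A$ with
$$u^\dagger=u,\qquad u^2=eu,\qquad \operatorname{Tr}u=2e.$$
For the positive definite integral form $\|w\|^2=\operatorname{Tr}(ww^\dagger)$ we have $\|u\|^2=2e^2$. The scheme of endomorphisms of bounded norm is finite and unramified over $X$. Hence so is $V_e$.

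**Lemma 10.** *Let $Z$ be a connected component of $V_e$.*

*(a) $Z$ is smooth of dimension $d-(g-1)$. If $N\ge3e$, then $Z\to X$ is a closed immersion.*

*(b) Some finite étale cover of $Z$ admits a finite morphism to $A_1\times A_{g-1}$.*

*(c) $\operatorname{cd}Z\le\dim Z-2$.*

*(d) Let $Z_1\subset V_{e_1}$ and $Z_2\subset V_{e_2}$ be components, with $N\ge3\max(e_1,e_2)$. Then no irreducible component of $Z_1\cap Z_2\subset X$ is complete.*

*Proof.* (a) The self-adjoint idempotent $u/e$ splits the Dieudonné crystal into orthogonal symplectic summands of ranks $2$ and $2g-2$. By Serre–Tate and Grothendieck–Messing theory, lifting a point of $V_e$ over a square-zero thickening amounts to choosing a Lagrangian lift of the Hodge filtration in each summand. So $V_e$ is smooth of dimension $1+g(g-1)/2=d-(g-1)$.

The matrix of $u$ on $A[N]\cong(\mathbb Z/N)^{2g}$ is constant on $Z$. Two geometric points of $Z$ over the same point of $X$ therefore satisfy $u-u'=Nw$ for an endomorphism $w$. If $N\ge3e$, then $\|w\|\le2\sqrt2\,e/N<1$, so $w=0$. A finite unramified map that is injective on geometric points is a closed immersion.

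(b) Since $e$ is invertible, $E=\operatorname{im}(u)$ and $A'=\operatorname{im}(e-u)$ are abelian subschemes over $Z$, of dimensions $1$ and $g-1$. Addition $E\times A'\to A$ is an isogeny whose kernel is killed by $e$. The polarization of $A$ pulls back to a product polarization of degree prime to $p$.

Over a finite étale cover $Z'\to Z$, choose a maximal isotropic subgroup of the kernel of the polarization of $A'$. The quotient $A''$ of $A'$ by this subgroup is principally polarized. The pair $(E,A'')$ defines a map $Z'\to A_1\times A_{g-1}$.

This map is quasi-finite, because $A$, its polarization and $u$ are recovered from $(E,A'')$ through isogenies of bounded degree prime to $p$. It is proper by the valuative criterion, because potentially good reduction is an isogeny invariant and $Z'\to X$ is finite.

(c) Since $A_1=\mathbb A^1$, the map $Z'\to A_{g-1}$ is affine. The variety $A_{g-1}$ is irreducible and not complete. Hence
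$$\operatorname{cd}Z=\operatorname{cd}Z'\le\operatorname{cd}A_{g-1}\le \tfrac12g(g-1)-1=\dim Z-2.$$

(d) Since $X$ is smooth, every irreducible component $C$ of the intersection satisfies
$$\dim C\ge d-2(g-1)=\tfrac12(g-1)(g-2)+1.$$
If $C$ were complete, (b) would give a complete subvariety of $A_{g-1}$ of the same dimension. But by van der Geer's theorem [vdG], complete subvarieties of $A_h$ have dimension at most $h(h-1)/2$ in every characteristic. For $h=g-1$ this is a contradiction. ∎

### 4.2. The Ekedahl–Oort curve

We use two known results.

**(E1)** (Oort [Oo2].) The Ekedahl–Oort strata of $X$ are indexed by sequences $\varphi(1),\dots,\varphi(g)$ with $\varphi(i)-\varphi(i-1)\in\{0,1\}$, where $\varphi(0)=0$. The stratum of $\varphi$ is nonempty of dimension $\sum_i\varphi(i)$.

Put $\psi(i)=\varphi(i)$ and $\psi(2g-i)=g-i+\varphi(i)$ for $0\le i\le g$. Let $\mathbb D$ be the Dieudonné module at a geometric point of the stratum. Then $H=\mathbb D/p\mathbb D$ has a complete flag $(H_i)$ with
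$$VH_i=H_{\psi(i)},\qquad F^{-1}H_i=H_{g+i-\psi(i)}.$$
The opposite convention for Dieudonné modules exchanges $F$ and $V$, which makes no difference below.

**(E2)** (Boxer [Bo, §§1.5–1.6], for all $p$; see also Goldring–Koskivirta [GK].) The stratification extends to the minimal compactification. The union $P_j$ of the extended strata of dimension at most $j$ is closed, and $P_j\setminus P_{j-1}$ is affine. Strata of $p$-rank zero do not meet the boundary.

Put $W=P_1$. It consists of the strata $\varphi=(0,\dots,0,\epsilon)$ with $\epsilon\in\{0,1\}$. These have $p$-rank zero, so $W$ is a complete curve inside $X$. Let $P$ be the normalization of the minimal compactification. Lemma 6, applied to the $d-1$ layers $j=2,\dots,d$, gives
$$\operatorname{cd}(P\setminus W)\le d-2.\tag{5}$$

The next proof uses the standard device of a superspecial sublattice, as in [LO].

**Lemma 11.** *If $g\ge3$, every geometric point of $W$ lies in the image of $V_e$ for some $e$ prime to $p$.*

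*Proof.* Let $A$ be the abelian variety at that point. Its Dieudonné module $\mathbb D$ carries a perfect alternating pairing $\langle\ ,\ \rangle$.

We have $\psi(\epsilon)=0$ and $\psi(g)=\psi(g+\epsilon)=\epsilon$. So (E1) gives
$$V^2H=H_\epsilon,\qquad F^{-1}H_\epsilon=H_{g+\epsilon},\qquad F^{-1}H_{g+\epsilon}=H.$$
Hence $F^2H\subset V^2H$. Equivalently,
$$F(F\mathbb D+V\mathbb D)\subset V(F\mathbb D+V\mathbb D).\tag{6}$$
Since $FH=\ker V$, the length of $(F\mathbb D+V\mathbb D)/V\mathbb D$ is
$$g-\dim(\ker V\cap VH)=\dim V^2H=\epsilon.$$

Put $\tau=V^{-1}F$ on $\mathbb D[1/p]$. This operator is semilinear for the square of the Frobenius of the Witt ring, and it preserves the pairing up to that automorphism. By (6) it maps the lattice $\mathbb D+\tau\mathbb D=V^{-1}(F\mathbb D+V\mathbb D)$ into itself. As it preserves the pairing, it maps this lattice onto itself.

The dual lattice $\mathbb D'=\mathbb D\cap\tau\mathbb D$ therefore satisfies $\tau\mathbb D'=\mathbb D'$ and has colength $\epsilon\le1$ in $\mathbb D$. It follows that $\mathbb D'$ is spanned by its $\mathbb Z_{p^2}$-submodule $\Delta$ of $\tau$-invariants. In particular, $A$ is supersingular.

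The sesquilinear form $h(x,y)=\langle x,Fy\rangle\bmod p$ has rank $g$ on $H$. The image of $\mathbb D'$ in $H$ has codimension at most one. The restriction of $h$ to this image thus has rank at least $g-2>0$. So there are $x,y\in\Delta$ with $h(x,y)\ne0$.

Suppose that $h(z,z)=0$ for all $z\in\Delta$. Taking $z=x+ty$, we find
$$t^p\,h(x,y)+t\,h(y,x)=0\qquad\text{for all }t\in\mathbb F_{p^2}.$$
This is impossible for a polynomial of degree $p$. Hence there is $z\in\mathbb D$ with $Fz=Vz$ and $\langle z,Fz\rangle$ a unit.

The span of $z$ and $Fz$ is the Dieudonné module of a supersingular elliptic curve $E$, and the pairing is perfect on it. We obtain $\iota_p:E[p^\infty]\to A[p^\infty]$ such that $\iota_p^\dagger\iota_p$ is an automorphism.

By [Oo1], $A$ is isogenous to $E^g$. So both sides of
$$\operatorname{Hom}(E,A)\otimes\mathbb Z_p\longrightarrow\operatorname{Hom}(E[p^\infty],A[p^\infty])$$
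have rank $4g$. The map is injective with torsion-free cokernel, hence bijective. Choose $\iota:E\to A$ congruent to $\iota_p$ modulo $p$. Then $e=\iota^\dagger\iota$ is a positive integer prime to $p$, and $u=\iota\iota^\dagger$ is a point of $V_e$. ∎

### 4.3. Proof of Theorem 9

Uniqueness is clear, since $\bar X$ is integral. Let $f$ be a formal section along $B$.

Suppose first that $g=2$. The locus of products of elliptic curves is the image of $V_1$. It is closed, and it is affine by Lemma 10(b). Its complement is the image, under the finite Torelli map, of the moduli scheme of smooth genus two curves with level structure. That scheme is affine by Igusa [Ig]. Lemma 6 gives $\operatorname{cd}X\le1=d-2$, and Lemma 7 finishes the proof. This is the analogue of the genus two argument in [BR2].

Now let $g\ge3$.

*Step 1: choice of subvarieties.* Apply Lemma 11 at the geometric generic points of $W$. We obtain a finite set $\mathsf E$ of integers prime to $p$ such that the images of the $V_e$, $e\in\mathsf E$, cover $W$. The same set works at every level.

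We may raise the level. Indeed, let $\pi$ be the finite quotient map from a higher level, and suppose that $\pi^*f$ extends to a global section. That section is invariant by uniqueness, so it descends to a section of $\mathcal E$. The completion of the descended section is $f$, because $\mathcal E\to\pi_*\pi^*\mathcal E$ remains injective after completion.

So assume $N\ge3\max\mathsf E$. Let $Z_1,\dots,Z_r\subset X$ be the components of the $V_e$, $e\in\mathsf E$, that meet $W$. They are smooth closed subvarieties covering $W$, and $G$ permutes them. Each closure $\bar Z_i\subset\bar X$ meets $B$, by Lemma 10(d) applied to $Z_i\cap Z_i$. By (C1), every irreducible component of $B$ meets some $\bar Z_i$.

*Step 2: extension along $\bar Z_i$.* Let $I_i$ be the ideal of $\bar Z_i$. On $X$, the sheaf $\mathcal E/I_i^n\mathcal E$ is filtered by vector bundles on $Z_i$. By Lemmas 7 and 10(c), the image of $f$ extends uniquely to a global section of $\mathcal E/I_i^n\mathcal E$.

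By uniqueness, these sections are compatible as $n$ varies. They form a formal section $f_i$ along $\bar Z_i$, and
$$(f_i)_y=f_y\qquad(y\in\bar Z_i\cap B).\tag{7}$$

*Step 3: gluing.* Let $C$ be an irreducible component of $Z_i\cap Z_j$. By Lemma 10(d), its closure $\bar C$ meets $B$. At a point of $\bar C\cap B$ the germs of $f_i$ and $f_j$ agree, by (7). By Lemma 8 they agree at every point of $\bar C$.

Now work on $X$ and consider the injection
$$\mathcal E\Big/\Big(\bigcap_iI_i^n\Big)\mathcal E\longrightarrow\bigoplus_i\mathcal E/I_i^n\mathcal E.$$
The tuple $(f_i)$ lies in its image. This can be checked on completed stalks, where the tuple is the image of the common germ. By the Artin–Rees lemma, the ideals $\bigcap_iI_i^n$ are cofinal with the powers of the ideal of $\bigcup_i Z_i$. So the $f_i$ glue to a formal section along $\bigcup_iZ_i$. Let $f_W$ be its restriction to a formal section along $W$.

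*Step 4: extension from $W$.* Extend $\mathcal E|_X$ to a reflexive sheaf on $P$. By (5) and Lemma 7, $f_W$ comes from a global section on $P$. Let $s\in H^0(X,\mathcal E)$ be its restriction. For some $a\geq 0$ we have $s\in H^0(\bar X,\mathcal E(aB))$.

The germs of $s$ and $f_i$ agree on the nonempty set $W\cap Z_i$. By Lemma 8 for $\mathcal E(aB)$, they agree along all of $\bar Z_i$. By (7) and Step 1, the germs of $s$ and $f$ then agree at some point of every component of $B$. By Lemma 8 again, they agree at every point of $B$. So $s$ has no pole along $B$, and its completion is $f$. ∎

## 5. A vanishing bound uniform in the characteristic

The next lemma is a version, for arbitrary coefficients, of the slope bound for Jacobi forms in [BR1]. The idea of restricting to torsion points comes from there.

**Lemma 12.** *There is a constant $C=C(g)$ with the following property. Let $M$ be an abelian group, let $j>\max(0,Ck)$, and let $\phi\in H^0(\mathcal U,\omega^k\otimes\mathcal L^j\otimes M)$. Suppose that every $T$ with $a(T)\ne0$ satisfies*
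$$T[(x,t)]\ge j\qquad\text{for all primitive }x\in\mathbb Z^{g-1}\text{ and all }t\in\mathbb Z.\tag{8}$$
*Then $\phi=0$.*

*Proof.* The sections satisfying (8) form a left exact functor of $M$, and each is defined over a finitely generated subgroup. We may therefore assume that $M=\mathbb Z$ or $\mathbb F_p$, and then that $M=\kappa$ is an algebraically closed field. Put $h=g-1$ and $n=h(h+1)/2$.

We first bound the vanishing order of modular forms. Let a nonzero section of $\omega^w$ on $\mathcal A_{h,\kappa}$ be given. Suppose that all its Fourier exponents $S$ satisfy $S[x]\ge\mu>0$ for all primitive $x$. Pull it back to the genus $h$ compactification of a level $N\in\{3,4\}$ invertible in $\kappa$. It vanishes to order at least $N\mu$ along $D$, so
$$N\mu\,(D\cdot L^{n-1})\le w\,(\omega\cdot L^{n-1}).$$
These intersection numbers are positive, and by flatness they do not depend on the fibre. Thus $\mu\le C_0w$ for a constant $C_0>0$ depending only on $h$.

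Now let $a(T)\neq 0$ and let $x$ be primitive. As a function of real $t$, the value $T[(x,t)]$ has the form $j(t-t_0)^2+s$. Apply (8) to an integer $t$ with $|t-t_0|\le\frac12$. This gives
$$T[(x,t)]\ge s\ge 3j/4\qquad\text{for all }t\in\mathbb R.\tag{9}$$

Let $\ell\geq 1$ be invertible in $\kappa$. By bilinearity of the Poincaré bundle, $\mathcal L^\ell$ is canonically trivial on the finite étale cover $\mathcal U[\ell]$ of $\mathcal A_{h,\kappa}$. So $\phi^\ell$ restricts to a section $\theta$ of $\omega^{k\ell}$ on $\mathcal U[\ell]$.

On Mumford's family the $\ell$-torsion points are $\zeta=\beta q^\alpha$, with $\beta\in\mu_\ell^h$ and $\alpha\in\ell^{-1}\mathbb Z^h$. Up to a root of unity, the value of $\theta$ at such a point is
$$\Big(\sum_Ta(T)\,\beta^r\,q^{T_\alpha}\Big)^{\ell},\qquad\text{where } T_\alpha[x]=T[(x,\alpha^tx)].$$

For $i\ge1$, the $i$-th coefficient of the characteristic polynomial of $\theta$ is a section of $\omega^{ik\ell}$ on $\mathcal A_{h,\kappa}$. By (9), its exponents satisfy $S[x]\ge3i\ell j/4$ for all primitive $x$. With $C=4C_0/3$, all these coefficients vanish. So $\theta$ is nilpotent, and hence zero. Thus $\phi$ vanishes on the dense set $\bigcup_\ell\mathcal U[\ell]$, and $\phi=0$. ∎

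**Proposition 13.** *If $cm>\max(0,CNk)$, then $H^0(B_\kappa,\omega^k(-mB)|_{B_\kappa})=0$ on every geometric fibre $\bar X_\kappa$.*

*Proof.* Put $\mathcal I_j=\mathcal O(-jD)$ on the normal variety $\bar X_\kappa$. The sheaf in question is filtered by the sheaves $\omega^k\otimes\mathcal I_j/\mathcal I_{j+1}$ with $cm\le j<c(m+1)$. Suppose that one of them has a nonzero section $s$.

Sections of such sheaves are determined at the generic points of $D$. So $s$ is not nilpotent in the bigraded ring that they form as $k$ and $j$ vary. The polynomial $\prod_{\gamma\in G}(t-\gamma s^N)$ has the root $s^N$, and therefore has a nonzero coefficient other than the leading one. For some $i\geq 1$ this gives a nonzero $G$-invariant section $s'$ of
$$\omega^{iNk}\otimes\mathcal I_{iNj}/\mathcal I_{iNj+1}.$$
By (C4), its restriction to $X'$ descends to a nonzero $\phi\in H^0(\mathcal U_\kappa,\omega^{iNk}\otimes\mathcal L^{ij})$.

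Let $w=(x,t)$ with $x$ primitive and $t\in\mathbb Z$. The vectors $w$ and $e_g$ are part of a basis of $\mathbb Z^g$. They are minimal vectors of the form for which this basis is orthonormal. Hence they are rays of a common maximal cone $\sigma$.

In the chart (C3) for $\sigma$, the section $s'$ is represented by a series whose exponents satisfy $T[v]\ge ij$ for all rays $v$. By (2), its terms with $T[e_g]=ij$ form the expansion of $\phi$. So every exponent of $\phi$ satisfies $T[w]\ge ij$. Since $ij>\max(0,C\,iNk)$, Lemma 12 gives $\phi=0$, a contradiction. ∎

## 6. Proofs of the main results

### Proof of Theorem 2

We first prove (a) for $R=\Lambda$ and $\mathcal E=L^a$, where $a$ is so large that $L^a$ has no higher cohomology. The module $Q=H^0(\bar X,L^a)^\vee$ is finitely generated and projective. For every $\Lambda$-module $M$ we have
$$H^0(\bar X,L^a\otimes M)=\operatorname{Hom}(Q,M),\qquad H^1(\bar X,L^a\otimes M)=0.\tag{10}$$

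The scheme $mB$ is proper and flat over $\Lambda$. By [EGA, 7.7.6] there is a finitely generated module $Q_m$ such that
$$H^0(mB,L^a\otimes M)=\operatorname{Hom}(Q_m,M),$$
functorially in $M$. The restriction maps correspond to homomorphisms $Q_m\to Q_{m+1}\to Q$.

By Proposition 13 there is an $m_1$ such that $\operatorname{Hom}(Q_{m+1},\kappa)\to\operatorname{Hom}(Q_m,\kappa)$ is injective for all $m\ge m_1$ and all algebraically closed fields $\kappa$ over $\Lambda$. By Nakayama's lemma, $Q_m\to Q_{m+1}$ is surjective for $m\ge m_1$. Since $Q_{m_1}$ is noetherian, these maps are isomorphisms from some $m_0$ on.

Every maximal ideal $\mathfrak p$ of $\Lambda$ has positive residue characteristic. Theorem 9, applied over the algebraic closure of $\Lambda/\mathfrak p$, shows that
$$Q_{m_0}/\mathfrak pQ_{m_0}\longrightarrow Q/\mathfrak pQ$$
is bijective. Hence $Q_{m_0}\to Q$ is surjective, and it splits because $Q$ is projective. Its kernel is then finitely generated and vanishes modulo every maximal ideal, so it is zero.

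Thus $H^0(\bar X,L^a\otimes M)\to H^0(mB,L^a\otimes M)$ is bijective for all $m\ge m_0$ and all $M$. Together with (10), this proves (a) for $L^a$. It also proves (a) for $L_R^a$, since any $R$-module can be viewed as a $\Lambda$-module.

For general $\mathcal E$ we use Bruinier's idea [Br] of pairing with sections of the dual. For large $a$, the bundle $\mathcal E^\vee\otimes L^a$ is generated by finitely many global sections. These give an exact sequence of vector bundles
$$0\to\mathcal E\to(L_R^a)^{\oplus r}\to\mathcal G\to0.$$
It is locally split, so it stays exact after twisting by $-mB$ and tensoring with $M$. The injection gives the vanishing of $H^0$ for every vector bundle. The vanishing of $H^0$ for $\mathcal G$ and of $H^1$ for $L_R^a$ then gives the vanishing of $H^1$ for $\mathcal E$. None of the thresholds for $m$ depends on $M$. This proves (a).

By (a), restriction from $\bar X_R$ to $mB_R$ is bijective on sections of $\mathcal E\otimes_R M$ for $m\ge m_0$. Lemma 5 gives (b) for finite length. Passing to the inverse limit gives (b) for infinite length. ∎

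### Proof of Theorem 1

For $N=3,4$, let $c_N$ be the integer $c$ in (C2). Choose $m_0>\max(0,Ck)$ divisible by $c_3c_4$. Take it so large that Theorem 2 applies to $\omega^k$ in length $Nm_0/c_N$ for both values of $N$. This choice does not depend on $M$.

For $m_0\le m\le\infty$, the truncation map $\mathrm{FM}_k^{<m}(M)\to\mathrm{FM}_k^{<m_0}(M)$ is injective. Indeed, suppose an element of the kernel has a first nonzero term $\phi_j$. Then $j\ge m_0$, and (1) shows that $\phi_j$ satisfies (8). This contradicts Lemma 12.

By the $q$-expansion principle, $\mathrm M_k(M)\to\mathrm{FM}_k^{<\infty}(M)$ is injective as well. It remains to show that $\mathrm M_k(M)\to\mathrm{FM}_k^{<m_0}(M)$ is surjective.

Let $f\in\mathrm{FM}_k^{<m_0}(M)$ and $N\in\{3,4\}$. By Lemma 4 and Theorem 2(b), the pullback of $f$ extends uniquely to a section of $\omega^k\otimes_{\mathbb Z}M$ on $\bar X$. By uniqueness, this section is invariant under $\mathrm{GSp}_{2g}(\mathbb Z/N)$. It descends to an element of
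$$H^0(\mathcal A_g[1/N],\omega^k\otimes M)=\mathrm M_k(M)[1/N]$$
whose first $m_0$ Fourier–Jacobi coefficients are those of $f$.

The class of $f$ in the cokernel is therefore killed by a power of 3 and by a power of 4. Hence it is zero. ∎

### Proof of Corollary 3

(a) We may assume that $\kappa$ is algebraically closed. Let $K$ be the canonical bundle of $X_\kappa$. Theorem 2(a) and formula (4) give
$$H^{d-i}(X_\kappa,\mathcal E^\vee\otimes K)=0\qquad(i=0,1)$$
for every vector bundle $\mathcal E$ on $\bar X_\kappa$. Every coherent sheaf on $X_\kappa$ is a quotient of some $\mathcal E^\vee\otimes K$. It follows first that $H^d$, and then that $H^{d-1}$, vanishes on all coherent sheaves.

(b) For $N\in\{3,4\}$, let $\pi:\tilde X\to\bar{\mathcal A}_g[1/N]$ be the level $N$ compactification for the given cone decomposition. Put $G'=\mathrm{GSp}_{2g}(\mathbb Z/N)$ and $\mathcal F_m=\mathcal J^m\cdot\pi^*\omega^k$.

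By [De], the pro-system $H^i(\tilde X,\mathcal F_m)$ does not depend on the compactification of $X$. By Theorem 2(a) it is pro-zero for $i=0,1$. By Hochschild–Serre, the equivariant cohomology $H^1_{G'}(\tilde X,\mathcal F_m)$ is pro-zero. By the Leray spectral sequence, so is its subsystem $H^1(\bar{\mathcal A}_g[1/N],(\pi_*\mathcal F_m)^{G'})$.

The systems $(\pi_*\mathcal F_m)^{G'}$ and $\omega^k\otimes\mathcal J^m$ are cofinal by the Artin–Rees lemma. So the system $H^1(\bar{\mathcal A}_g,\omega^k\otimes\mathcal J^m)$ is pro-zero after inverting 3, and also after inverting 4. Hence it is pro-zero. ∎
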